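# Invariant random subgroups of affine groups and measure rigidity in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a global field of characteristic $p>0$ and $\Sigma<\mathrm{GL}_n(k)$ a finitely generated group, which may be arbitrarily thin. Assume that its Zariski closure is connected and semisimple, and acts completely reducibly without non-zero fixed vectors. Let $M<k^n$ be a finitely generated $\mathbb F_p[\Sigma]$-module.

**Theorem.** *Every ergodic $\Sigma$-invariant probability measure on the Pontryagin dual of $M$ is the average of the Haar measures on finitely many cosets of closed subgroups.*

This is the counterpart in characteristic $p$ of the classification of invariant measures on tori by Bourgain–Furman–Lindenstrauss–Mozes and Benoist–Quint. It fails over fields of transcendence degree two.

**Corollary.** *The group $\Sigma\ltimes M$ has only countably many ergodic invariant random subgroups contained in $M$. Up to conjugation, each is the kernel of a random homomorphism from an almost normal subgroup to a finite group.*

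**Corollary.** *Let $\Sigma<\mathrm{SL}_n(\mathbb F_q[t])$ be finitely generated and Zariski dense, with adjoint trace field $\mathbb F_q(t)$. Then Haar measure is the only non-atomic invariant probability measure on $(\mathbb F_q((1/t))/\mathbb F_q[t])^n$.*

## 1. Introduction

### 1.1. Invariant random subgroups

An *invariant random subgroup* (IRS) of a countable group $\Gamma$ is a conjugation invariant Borel probability measure on the compact space $\mathrm{Sub}(\Gamma)\subset\{0,1\}^\Gamma$ of its subgroups [AGV]. The model for their classification is the Stuck–Zimmer theorem on higher rank lattices [SZ].

Glasner [Gl] took up the case of general linear groups. He proved a structure theorem for the IRS that are visible in the semisimple quotient, and showed that amenable IRS lie in the amenable radical. Bader, Duchesne and Lécureux [BDL] extended the last statement to all groups. These results do not say what happens *inside* the radical. We settle this for affine groups $\Gamma=\Sigma\ltimes M$ over global fields of positive characteristic.

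The question is one of measure rigidity. A subgroup of index $p$ in $M$ is the kernel of a character. So classifying IRS requires classifying the $\Sigma$-invariant measures on
$$X=\widehat M=\mathrm{Hom}(M,\mathbb F_p).$$
For $M=\mathbb F_q[t]^n$ this is the torus $(\mathbb F_q((1/t))/\mathbb F_q[t])^n$.

The corresponding problem for $\mathbb R^n/\mathbb Z^n$ goes back to Furstenberg [F2]. It was solved in [BFLM] and [BQ], with further cases in [HS]. Those proofs belong to characteristic zero: they use the discretized sum-product theorem over $\mathbb R$, or an exponential drift along connected groups of translations. In characteristic $p$ the torus has a continuum of closed subgroups, and the Frobenius map produces exotic measures for commutative groups. To our knowledge the problem was open even for Zariski dense free subgroups of $\mathrm{SL}_2(\mathbb F_p[t])$.

Related classifications of IRS exist when the acting group is very large: for real affine groups [BBT], for the full automorphism group of an $\mathbb F_p$-vector space [BGK2], and for finitary special linear groups [AL].

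### 1.2. Examples

**Example 1.1.** *Almost normal subgroups.* A subgroup $N\le M$ is *almost normal* if its $\Sigma$-orbit is finite. A uniformly random conjugate of $N$ is an IRS.

**Example 1.2.** *Homogeneous measures.* Let $N\le M$ and $\xi\in\widehat N$, and suppose that the pair $(N,\xi)$ has a finite $\Sigma$-orbit. Average the Haar measure of the coset $\{x\in X: x|_N=\xi\}$ over this orbit. We call the resulting measure *homogeneous*.

**Example 1.3.** *Random kernels.* Let $\Sigma_0<\Sigma$ be a finite index subgroup stabilizing $N\le M$. Let $x\in\mathrm{Hom}(N,\mathbb F_p^r)=\widehat{N^r}$, with $r\ge0$, be distributed according to a homogeneous $\Sigma_0$-invariant measure. Conjugating $\ker x$ by a random coset representative of $\Sigma_0$ gives an IRS, which we call *algebraic*. The kernel of a Haar random character is a non-atomic example.

**Example 1.4.** *Commutative groups.* For $\Sigma=\langle t\rangle$ and $M=\mathbb F_p[t^{\pm1}]$ we get the lamplighter group, which has a continuum of ergodic IRS [BGK1]. Higher rank does not restore rigidity: the group $\langle t,1+t\rangle$ preserves many non-homogeneous measures on Ledrappier's shift [Ei].

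**Example 1.5.** *Transcendence degree two.* Let $\Sigma_1<\mathrm{SL}_2(\mathbb F_p[s])$ and $\Sigma_2<\mathrm{SL}_2(\mathbb F_p[t])$ be finitely generated and Zariski dense. Then $\Sigma_1\times\Sigma_2$ acts on
$$M=\mathbb F_p[s]^2\otimes_{\mathbb F_p}\mathbb F_p[t]^2=\mathbb F_p[s,t]^4$$
with connected, semisimple and irreducible Zariski closure. Let $x_1,x_2$ be independent Haar random characters of the two factors. The law of $x_1\otimes x_2$ is invariant and ergodic, and its Fourier coefficient at a tensor $w$ is $p^{-\operatorname{rank}w}$. It is not homogeneous, since the Fourier transform of a homogeneous measure takes finitely many values.

### 1.3. The main theorems

We work under the following hypothesis, which allows non-split extensions.

> **(H)** $k$ is a global field of characteristic $p>0$. The group $\Sigma<\mathrm{GL}_n(k)$ is finitely generated. Its Zariski closure is connected and perfect, and has no trivial composition factor on $\bar k^n$. Finally, $M<k^n$ is a Noetherian $\mathbb F_p[\Sigma]$-module.

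If $\bar k^n$ is completely reducible, every finitely generated submodule is Noetherian (Lemma 2.4).

**Theorem 1.6.** (Main theorem, measure version) *Under (H), every ergodic $\Sigma$-invariant probability measure on $\widehat M$ is homogeneous. There are only countably many such measures.*

**Theorem 1.7.** (Main theorem, IRS version) *Under (H), every ergodic IRS of $\Sigma\ltimes M$ that is contained in $M$ is algebraic. There are only countably many such IRS.*

If $\Sigma$ has trivial amenable radical, then by [Gl] Theorem 1.7 lists all ergodic amenable IRS of $\Sigma\ltimes M$. By Example 1.5, Theorem 1.6 does not extend to all finitely generated fields.

**Theorem 1.8.** (Main theorem, simple version) *Let $n\ge2$ and let $\Sigma<\mathrm{SL}_n(\mathbb F_q[t])$ be finitely generated and Zariski dense. Assume that the elements $\operatorname{tr}(\sigma)\operatorname{tr}(\sigma^{-1})$, $\sigma\in\Sigma$, generate the field $\mathbb F_q(t)$. Put $M=\mathbb F_q[t]^n$. Then:*

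1. *Every non-zero almost normal subgroup of $M$ has finite index.*
2. *Haar measure is the only non-atomic invariant probability measure on $\widehat M$.*
3. *Finite $\Sigma$-orbits in $\widehat M$ equidistribute as their size tends to infinity.*

Some condition on traces is necessary, as subgroups of $\mathrm{SL}_n(\mathbb F_p[t^p])$ show.

**Remark 1.9.** The papers [BFLM] and [BQ] also classify *stationary* measures. We do not obtain this. Our proof uses exact invariance, which is the case relevant to IRS.

The proof studies the entropy of a random character restricted to finite subspaces of $M$. Non-amenability forces every ergodic measure other than Haar to have an entropy deficit of a uniform size. From a counterexample with nearly maximal entropy we build one whose convolution powers all keep this deficit. The theorem of Gowers, Green, Manners and Tao on Marton's conjecture then yields a subspace carrying almost no entropy. Submodularity spreads this over a whole submodule, where it forces an atom.

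The use of entropy of convolutions follows Lindenstrauss, Meiri and Peres [LMP], and additive combinatorics is also central to [BFLM]. Lemma 4.1 adapts Burger's argument for relative property (T) [Bu]. The minimal subspace in Proposition 4.2 is a familiar device from Harder–Narasimhan filtrations and from [Pe].

### 1.4. Non-free actions on probability spaces

In terms of actions, we get a dichotomy of Stuck–Zimmer type that holds even when $\Sigma$ is free.

**Theorem 1.10.** (Main theorem, p.m.p. version) *Let $\Sigma$ and $M$ be as in Theorem 1.8. In every ergodic probability measure preserving action of $\Sigma\ltimes M$, either the action is essentially free or almost every $M$-orbit is finite.*

## 2. Preliminary proofs

Throughout, $S$ is a finite symmetric generating set of $\Sigma$ containing $1$. Modules are $\mathbb F_p[\Sigma]$-modules. Dimensions and spans are over $\mathbb F_p$ unless stated otherwise, and logarithms are to base $p$. We write $e(a)=\exp(2\pi ia/p)$.

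### 2.1. Basic representations

**Definition 2.1.** A representation $\rho:\Sigma\to\mathrm{SL}_d(k)$ with $d\ge2$ is *basic* if it is absolutely irreducible on every finite index subgroup. We denote the span of $\rho(\Sigma)$ by $A_\rho(\Sigma)$.

We use two known results.

- A finitely generated prime algebra of Gelfand–Kirillov dimension one over a field is a finite module over its center, and the center is finitely generated [SW].
- *Furstenberg's lemma* [F1], whose proof works over every local field. A subgroup of $\mathrm{PGL}_d$ preserving a probability measure on projective space is either bounded or has a reducible subgroup of finite index.

**Lemma 2.2.** *Let $\rho$ be basic, $A=A_\rho(\Sigma)$, and $Z$ the center of $A$.*

1. *$Z$ consists of scalars and contains a transcendental element $u$ such that $A$ is a finite $\mathbb F_p[u]$-module. The algebra $D=\mathbb F_p(u)A$ is simple, with center $\operatorname{Frac}Z$.*
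2. *Let $K=\mathbb F_p((1/u))$ and let $J\neq0$ be a finitely generated $D$-module. No finite index subgroup of $\Sigma$ preserves a probability measure on the projective space of $J\otimes_{\mathbb F_p(u)}K$, or on that of its dual.*
3. *Let $k_\rho$ be the field generated by the coefficients of the characteristic polynomials of the conjugation operators $\operatorname{Ad}\rho(\sigma)$ on $M_d(k)$. Then $[k:k_\rho]<\infty$. For every normal subgroup $\Sigma_0$ of finite index, $k_\rho$ lies in the fraction field of the center of $A_\rho(\Sigma_0)$.*

*Proof.* (1) By Burnside's theorem $kA=M_d(k)$. So $A$ is prime and $Z$ consists of scalars. The group $\rho(\Sigma)$ is infinite. The entries of $\rho(S^m)$ lie in a Riemann–Roch space of dimension $O(m)$, so $A$ has Gelfand–Kirillov dimension one. Now [SW] and Noether normalization give $u$. The algebra $D$ is prime and finite dimensional over $\mathbb F_p(u)$, hence simple, and its center is $\mathbb F_p(u)Z$.

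(2) Let $K'$ be a finite extension of $K$ containing the images of all $\mathbb F_p(u)$-embeddings $\iota:k\to\bar K$. The composition factors of $k^d\otimes_{\mathbb F_p(u)}K'$ are the representations $\rho^\iota$. The simple $D$-module embeds in $k^d$, so every composition factor of $J\otimes K'$ is also of this form.

Each $\rho^\iota(\Sigma)$ is unbounded. Otherwise its additive span would be bounded, whereas this span contains all powers of $u$. As determinants are $1$, it is unbounded in $\mathrm{PGL}_d(K')$. It is also irreducible on finite index subgroups. Both properties pass to duals and to finite index subgroups.

An invariant measure on the projective space of $J\otimes K$, or of its dual, would induce one on the projective space of some composition factor. This contradicts Furstenberg's lemma.

(3) Let $k_0$ be the fraction field in question. By (1), $D_0=k_0A_\rho(\Sigma_0)$ is central simple over $k_0$, so $D_0\otimes_{k_0}k=M_d(k)$. Conjugation by $\Sigma$ preserves $D_0$ and is $k_0$-linear. Hence $k_\rho\subset k_0$.

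Suppose that $k_\rho$ is algebraic over $\mathbb F_p$. Then the ratios of the eigenvalues of each $\rho(\sigma)$ are roots of unity, and hence so are the eigenvalues. All traces of $A$ then lie in the finite field of constants of $k$. But some $a\in A$ has non-zero trace, and $\operatorname{tr}(ua)=u\operatorname{tr}(a)$, a contradiction. So $k_\rho$ contains a transcendental element and $[k:k_\rho]<\infty$. $\square$

### 2.2. Admissible modules

**Definition 2.3.** A module $M$ is *admissible* if:

- it has a finite filtration $0=M_0\le\dots\le M_h=M$ in which each quotient is a finitely generated $A_\rho(\Sigma)$-module for some basic $\rho$;
- $\dim\operatorname{span}(S^mW)=O(m)$ for every finite subspace $W$.

Admissible modules are Noetherian, by Lemma 2.2(1). Admissibility passes to quotient modules and to finite index subgroups of $\Sigma$. By separating the $\mathbb F_p[u]$-torsion, we may refine the filtration so that each quotient is either finite or free over the corresponding ring $\mathbb F_p[u]$. We call the latter quotients *free*.

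**Lemma 2.4.** *Under (H), $M$ is admissible. In the completely reducible case it suffices to assume that $M$ is finitely generated.*

*Proof.* After a finite extension of $k$, there is an invariant flag $0=V_0<\dots<V_h=k^n$ with absolutely irreducible quotients $\rho_i$. The Zariski closure is perfect, so $\det\rho_i=1$. No $\rho_i$ is trivial, so $\dim\rho_i\ge2$. The closure is connected, so finite index subgroups are Zariski dense. Thus each $\rho_i$ is basic.

Take $M_i=M\cap V_i$. These modules are finitely generated because $M$ is Noetherian. The growth condition follows from Riemann–Roch. In the completely reducible case, a finitely generated $M$ embeds in the sum of its projections to the irreducible summands, and each of these is Noetherian. $\square$

**Lemma 2.5.** *Let $M\ne0$ be admissible, without non-zero finite orbits. Then the averaging operator over $S$ has norm $\theta<1$ on $\ell^2(M\setminus\{0\})$.*

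*Proof.* Otherwise, since $1\in S$, there are almost invariant vectors. They give an invariant mean $\mathfrak m$ on $M$ with $\mathfrak m(\{0\})=0$. All other points have infinite orbits, so they are null as well.

Let $j\ge1$ be least such that some coset $Y$ of $M_j$ has positive mean. A finite index subgroup $\Sigma_0$ stabilizes $Y$. All cosets of $M_{j-1}$ are null, so $Q=M_j/M_{j-1}$ is infinite and hence free. Normalize $\mathfrak m$ on $Y$. The iterated mean
$$B\mapsto\mathfrak m_v\mathfrak m_w\,1_B(v-w+M_{j-1})$$
is a $\Sigma_0$-invariant mean on $Q$ vanishing on $\{0\}$. It induces a $\Sigma_0$-invariant probability measure on the projective space of $Q\otimes K$, contrary to Lemma 2.2(2). $\square$

### 2.3. Entropy

For a random character $x\in X$ and a finite subspace $W\le M$, let $H_W(x)\le\dim W$ be the Shannon entropy of $x|_W$.

We use submodularity in the following form. If each of $Y_1,Y_2$ determines $Z_1$, and together they determine $Z_2$, then
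$$H(Z_1)+H(Z_2)\le H(Y_1)+H(Y_2).\tag{2.1}$$
In particular $H_{V\cap W}+H_{V+W}\le H_V+H_W$.

For random variables $Y_1,Y_2$ in an abelian group, with independent copies $Y_1',Y_2'$, put
$$d[Y_1;Y_2]=H(Y_1'-Y_2')-\tfrac12H(Y_1)-\tfrac12H(Y_2).$$

**Theorem 2.6.** ([GGMT1] for $p=2$, [GGMT2] in general) *There is $c_p$ with the following property. For any random variables $Y_1,Y_2$ in a finite $\mathbb F_p$-vector space, the uniform variable $Y$ on some subspace satisfies $d[Y_1;Y]\le c_p\,d[Y_1;Y_2]$.*

**Corollary 2.7.** *Let $x,x'$ be independent random characters with the same law, and put $\delta=H_W(x+x')-H_W(x)$. There is a subspace $V\le W$ with*
$$H_V(x)\le2c_p\delta,\qquad \dim V\ge\dim W-H_W(x)-2c_p\delta.$$

*Proof.* Apply the theorem to $x|_W$ and $-x|_W$, whose distance is $\delta$. Let $Y$ be uniform on the resulting subspace $U\le\widehat W$ and independent of $x$. Put $T=H(x|_W-Y)$. The numbers $T-H_W(x)$ and $T-\dim U$ are non-negative, and their sum is at most $2c_p\delta$. For the annihilator $V$ of $U$ we have $H_V(x)=T-\dim U$ and $\dim V=\dim W-\dim U\ge\dim W-T$. $\square$

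## 3. Proof of the main theorem

### 3.1. The main technical theorem

**Definition 3.1.** A probability measure on $X$ is *diffuse* if the law of $x|_N$ has no atoms for every non-zero almost normal subgroup $N$.

Diffuseness passes to absolutely continuous measures. It is also preserved by adding an independent random character.

**Theorem 3.2.** *If $M$ is admissible, then every diffuse invariant probability measure on $\widehat M$ is Haar measure.*

This is proved in Section 4. Here we deduce the theorems of the introduction from it.

### 3.2. Reduction to the diffuse case

Assume (H) and keep the flag of Lemma 2.4. For an almost normal subgroup $N$, let $N_i$ be the image of $N\cap V_i$ in $V_i/V_{i-1}$, and define
$$\operatorname{rk}N=\sum_i\dim_{k_{\rho_i}}(k_{\rho_i}N_i).$$
By Lemma 2.2(3), this integer is bounded independently of $N$.

**Lemma 3.3.** *If $N\le N'$ are almost normal and have equal rank, then $N'/N$ is finite.*

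*Proof.* Take a normal finite index subgroup $\Sigma_0$ stabilizing both, and let $Z_i$ be the center of $A_{\rho_i}(\Sigma_0)$. Since $k_{\rho_i}\subset\operatorname{Frac}Z_i$, the finitely generated $Z_i$-modules $N_i\le N_i'$ have the same span over $\operatorname{Frac}Z_i$. Their quotient is therefore a finitely generated torsion module, and so it is finite. $\square$

**Proposition 3.4.** *Let $\mu$ be an invariant probability measure on $X$. There is an almost normal subgroup $N$ such that the law of $x|_N$ has an atom and, for every atom $\xi$, the measure $\mu$ conditioned on $\{x|_N=\xi\}$ is the Haar measure of this coset.*

*Proof.* Among the almost normal subgroups on which $x$ has an atom, choose $N$ of maximal rank. The zero subgroup is one candidate. Let $\Sigma_0$ be a finite index subgroup stabilizing $N$.

The vectors of $M/N$ with finite $\Sigma_0$-orbit form a submodule, which is finite because $M/N$ is Noetherian. Replace $N$ by its preimage. There is still an atom, and now $M/N$ has no non-zero finite orbits.

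An atom $\xi$ has a finite $\Sigma_0$-orbit, so after shrinking $\Sigma_0$ we may assume that it is fixed. Let $\mu'$ be the conditional measure, and let $x,y$ be independent with law $\mu'$. Then $x-y$ has a $\Sigma_0$-invariant law on $\widehat{M/N}$.

This law is diffuse. Indeed, a non-zero almost normal subgroup $N'/N$ is infinite, so $\operatorname{rk}N'>\operatorname{rk}N$ by Lemma 3.3. Hence $x|_{N'}$ has no atoms, and neither does $(x-y)|_{N'}$.

By Theorem 3.2, $x-y$ is Haar distributed. Thus $|\widehat{\mu'}(v)|^2=0$ for all $v\notin N$, which is the assertion. $\square$

*Proof of Theorem 1.6.* By Proposition 3.4 and invariance, $\mu$ dominates a positive multiple of a homogeneous measure. If $\mu$ is ergodic, the two measures coincide.

There are countably many almost normal subgroups, since each is a finitely generated module over a finite index subgroup. A character $\xi\in\widehat N$ fixed by a finite index subgroup factors through the corresponding coinvariants of $N$, which are finite. So there are countably many homogeneous measures. $\square$

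### 3.3. From measures to subgroups

*Proof of Theorem 1.7.* Let $\Delta\le M$ be an ergodic IRS. Given $\Delta$, choose $x$ Haar randomly in its annihilator. Apply Proposition 3.4 to the law of $x$, obtaining $N$.

Given $\Delta$, the event $x|_N=\xi$ has probability either $0$ or $[N:N\cap\Delta]^{-1}$, and the latter value occurs for $\xi=0$. Hence $0$ is an atom. For $v\notin N$ the proposition gives
$$0=\mathbb E\big[1_{x|_N=0}\,e(x(v))\big]=\mathbb E\big[[N:N\cap\Delta]^{-1}\,1_{v\in N+\Delta}\big].$$
So $\Delta\le N$ almost surely on the event $[N:N\cap\Delta]<\infty$, and this event has positive probability. Fix $r$ such that $\Delta$ has index $p^r$ in $N$ with positive probability.

Let $\Sigma_0$ be a normal finite index subgroup stabilizing $N$. The law of $\Delta$ is the average of the translates of a $\Sigma_0$-ergodic measure $\nu$. We may take $\nu$ to be carried by subgroups of index $p^r$ in $N$.

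Choosing a uniformly random isomorphism $N/\Delta\to\mathbb F_p^r$ lifts $\nu$ to a $\Sigma_0$-invariant measure on $\mathrm{Hom}(N,\mathbb F_p^r)$. Almost every ergodic component of the lift projects to $\nu$. These components are homogeneous, by Theorem 1.6 for $\Sigma_0$ and $N^r<k^{nr}$. Thus $\Delta$ is algebraic. Countability also follows from Theorem 1.6. $\square$

### 3.4. The simple version and non-free actions

*Proof of Theorem 1.8.* Let $\rho$ be the given representation over $k=\mathbb F_q(t)$. The element $u$ of Lemma 2.2 is a non-constant polynomial, so $M$ is finite over $\mathbb F_p[u]$ and (H) holds.

The assumption on traces gives $k_\rho=k$. By irreducibility, every non-zero almost normal subgroup has rank $n$, so Lemma 3.3 gives (1). A homogeneous measure is therefore either Haar or finitely supported, and Theorem 1.6 gives (2).

For (3), note that $D=M_n(k)$, so Lemma 4.1 below applies to $L=M$. For independent uniform points $x,y$ of a finite orbit $O$, it gives
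$$\mathbb P(x|_{L_m}=y|_{L_m})\le|O|^{-1}+Cp^{-cm}.$$
The event on the left is clopen. So every limit measure as $|O|\to\infty$ is non-atomic, and hence is Haar. $\square$

*Proof of Theorem 1.10.* Let $\Delta$ be the stabilizer of a random point. Then $\Delta\cap M$ is an ergodic IRS. By Theorems 1.7 and 1.8(1), it is either almost surely of finite index in $M$ or almost surely zero. In the first case the $M$-orbits are finite.

In the second case, suppose that some $\gamma\ne1$ lies in $\Delta$ with positive probability. Its linear part $\sigma$ is non-trivial, so $(1-\sigma)M$ is infinite and $\gamma$ has infinitely many $M$-conjugates. They all lie in $\Delta$ with the same positive probability, so two of them do so simultaneously with positive probability. Their quotient is a non-zero element of $M$, a contradiction. $\square$

## 4. Diffuse measures

We now prove Theorem 3.2. Let $M\neq0$ be admissible and suppose that $X$ carries a diffuse invariant measure. Then $M$ has no non-zero finite orbits, since such an orbit would span a finite almost normal subgroup.

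Fix a finite generating subspace $W_0$ and put $W_m=\operatorname{span}(S^mW_0)$. Choose $R$ with $\dim W_m\le Rm$ for all $m\ge1$.

### 4.1. Every subspace carries entropy

**Lemma 4.1.** *For every basic $\rho$ there is $c>0$ with the following property. Let $L$ be a finitely generated $A_\rho(\Sigma)$-module, free over $\mathbb F_p[u]$, such that $L\otimes\mathbb F_p(u)$ is a simple $D$-module. Fix an $\mathbb F_p[u]$-basis, and let $L_m$ be the span of the elements $u^ib$ with $0\le i<m$ and $b$ in the basis. There is $C$ such that every invariant probability measure $\lambda$ on $\widehat L$ satisfies*
$$\lambda\{z\ne0:\ z|_{L_m}=0\}\le Cp^{-cm}.$$

*Proof.* The $K$-representation $E=L\otimes K$ is independent of $L$ up to isomorphism. Fix a norm on $E^*$ and an integer $\ell\ge1$ such that all $\sigma\in S$ have operator norm at most $p^\ell$.

By Lemma 2.2(2) and weak-$*$ compactness, there is $\kappa>0$ such that every probability measure on the projective space of $E^*$ is moved by some $\sigma\in S$ by at least $\kappa$ in total variation. Neither $\ell$ nor $\kappa$ depends on $L$.

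The residue pairing identifies $\widehat L$ equivariantly with the quotient of $E^*$ by the lattice $\mathrm{Hom}_{\mathbb F_p[u]}(L,\mathbb F_p[u])$. Let $B_m=\{z\in E^*:0<\|z\|\le p^{-m}\}$. For large $m$, the quotient map is injective on $B_m\cup\{0\}$, so we may regard $B_m$ as a subset of $\widehat L$. Put $a_m=\lambda(B_m)$.

For $\sigma\in S$ and large $m$ we have
$$\sigma_*(\lambda|_{B_m})=\lambda|_{\sigma B_m},\qquad B_{m+\ell}\subset\sigma B_m\subset B_{m-\ell}.$$
Projecting $\lambda|_{B_m}$ to projective space gives
$$\kappa a_m\le a_{m-\ell}-a_{m+\ell}.$$
Hence $(1+\kappa)a_{m+\ell}\le a_{m-\ell}$. So $a_m=O(p^{-cm})$ with $c=\log(1+\kappa)/2\ell$, uniformly in $\lambda$.

Finally, a non-zero character vanishing on $L_m$ lies in $B_{m-O(1)}$, where the constant depends only on $L$ and the basis. $\square$

**Proposition 4.2.** *If $x$ has a diffuse invariant law, then $\inf_V H_V(x)/\dim V>0$, where $V$ ranges over the non-zero finite subspaces of $M$.*

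*Proof.* For $s>0$ put $F(V)=H_V(x)-s\dim V$. This function is submodular and $\Sigma$-invariant. Suppose that it takes a negative value, and choose $V$ minimal under inclusion with $F(V)<0$. Then $F(V')\ge F(V)$ for all $V'\le V$. So for every finite subspace $W$ and every $\sigma\in\Sigma$,
$$F(W+\sigma V)\le F(W)+F(\sigma V)-F(W\cap\sigma V)\le F(W).$$
Adding translates one at a time, we see that $U_m=\operatorname{span}(S^mV)$ satisfies
$$H_{U_m}(x)\le s\dim U_m\le sRm+O(1).\tag{4.1}$$

Let $N=\bigcup_mU_m$, and let $j$ be least with $N\cap M_j\ne0$. The submodule $N\cap M_j$ is infinite and embeds in $M_j/M_{j-1}$, so this quotient is free. Hence $N\cap M_j$ contains a submodule $L$ as in Lemma 4.1.

There are only finitely many free quotients. Let $c$ be the least of their constants from Lemma 4.1. Choose $\ell'$ so that each of their elements $u$ is represented by a combination of elements of $S^{\ell'}$. Then $c$ and $\ell'$ do not depend on $V$, and $L_m\subset U_{\ell'm+O(1)}$.

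Let $y$ be an independent copy of $x$. By diffuseness, $(x-y)|_L\ne0$ almost surely. Shannon entropy dominates collision entropy, so Lemma 4.1 gives
$$H_{L_m}(x)\ge-\log\mathbb P(x|_{L_m}=y|_{L_m})\ge cm-O(1).$$
Comparing with (4.1) yields $s\ge c/(R\ell')$. $\square$

### 4.2. An entropy gap below Haar measure

Fix an ultrafilter $\mathcal U$ on $\mathbb N$ containing all sets of density one. For a random character $x$ with law $\nu$, define
$$\mathsf h(x)=\mathsf h(\nu)=\lim_{\mathcal U}\frac{H_{W_m}(x)}m,\qquad \mathsf h_{\max}=\lim_{\mathcal U}\frac{\dim W_m}m.$$
The entropy of a finite mixture differs from the average entropy by a bounded amount. So $\mathsf h$ is affine, and it is Lipschitz in total variation.

For fixed $i$, linear growth gives $\dim W_{m+i}-\dim W_{m-i}=o(m)$ along $\mathcal U$. It follows that $\mathsf h(\sigma\nu)=\mathsf h(\nu)$ for every $\sigma\in\Sigma$.

Call a measure *virtually invariant* if it is invariant under a finite index subgroup. Averaging such a measure over its finite orbit gives an invariant measure with the same value of $\mathsf h$.

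Haar measure is ergodic, because all non-zero orbits in $M$ are infinite. By the uniform ergodic decomposition [Va], there is an invariant Borel set $X_{\rm gen}$ that is conull for Haar measure and null for every other ergodic measure. We may assume that $X_{\rm gen}=-X_{\rm gen}$. Points outside $X_{\rm gen}$ are called *singular*, and so are measures carried by such points.

**Lemma 4.3.** *There is $\eta>0$ such that every virtually invariant probability measure $\nu$ has the following properties.*

1. *If $\nu(X_{\rm gen})=1$, then $\mathsf h(\nu)=\mathsf h_{\max}$.*
2. *If $\nu$ is singular, then $\mathsf h(\nu)\le\mathsf h_{\max}-\eta$.*

*Proof.* By averaging, we may assume that $\nu$ is invariant. In case (1) it is Haar measure.

For (2), let $\sigma_m$ be a product of $m$ independent uniform elements of $S$, and put
$$f_{m,v}(x)=\mathbb E\,e(x(\sigma_mv)).$$
The averaging operator over $S$ on $L^2(\nu)$ is a self-adjoint contraction without the eigenvalue $-1$. Hence $f_{m,v}$ converges in $L^2(\nu)$ to the Fourier coefficient at $v$ of the ergodic component of $x$.

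Almost no component is Haar. So, given $\delta>0$, there are a finite set $\Phi\subset W_i\setminus\{0\}$, for some $i$, and $\beta>0$ such that
$$T_m=\Big\{x:\max_{v\in\Phi}|f_{m-i,v}(x)|\ge\beta\Big\}$$
has $\nu$-measure at least $1-\delta$ for all large $m$.

Membership in $T_m$ depends only on $x|_{W_m}$. By Parseval's identity and Lemma 2.5, the Haar measure of $T_m$ is at most $|\Phi|\beta^{-2}\theta^{2(m-i)}$. Consequently
$$H_{W_m}(x)\le\dim W_m-(1-\delta)\,2m\log(1/\theta)+O(1).$$
Let $\delta\to0$ and take $\eta=2\log(1/\theta)$. $\square$

### 4.3. A nearly extremal counterexample

Let $\mathcal C$ be the set of virtually invariant, diffuse, singular probability measures. If Theorem 3.2 fails, conditioning a counterexample on the singular points shows that $\mathcal C\ne\emptyset$. We assume this from now on and put
$$\mathsf h^*=\sup_{\mathcal C}\mathsf h\le\mathsf h_{\max}-\eta.$$

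**Lemma 4.4.** *There is an invariant $\mu\in\mathcal C$ such that $\mathsf h(\nu)\ge\mathsf h^*-\eta/2$ for every virtually invariant probability measure $\nu$ bounded by a multiple of $\mu$.*

*Proof.* Choose an invariant $\mu_0\in\mathcal C$ with $\mathsf h(\mu_0)>\mathsf h^*-\eta/2$. On invariant Borel sets, the function $B\mapsto\mu_0(B)\,\mathsf h(\mu_0(\cdot\mid B))$ is additive and bounded by $\mathsf h_{\max}\mu_0(B)$. It is therefore given by integrating a bounded invariant function $g$ against $\mu_0$.

Approximating densities by simple functions shows that $\mathsf h(\nu)=\int g\,d\nu$ for every invariant $\nu$ bounded by a multiple of $\mu_0$. Let $\mu$ be $\mu_0$ conditioned on $\{g>\mathsf h^*-\eta/2\}$. The virtually invariant case follows by averaging. $\square$

Fix such a $\mu$. The next lemma combines the gap with the entropy inequalities of Kaimanovich–Vershik [KV] and Ruzsa [Ru] to obtain an almost sure statement.

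**Lemma 4.5.** *Let $a,b,c$ be independent random characters with virtually invariant laws, where the law of $b$ is bounded by a multiple of $\mu$. Almost surely, if $a+b$ and $b+c$ are singular, then so are $a+b+c$ and $a-c$.*

*Proof.* Let $w$ denote either $a+b+c$ or $a-c$. Suppose that the event
$$Q=\{a+b\text{ and }b+c\text{ are singular},\ w\in X_{\rm gen}\}$$
has positive probability. It is invariant under the diagonal action. From now on, consider all variables conditioned on $Q$. Their laws remain virtually invariant.

The laws of $a+b$ and $b+c$ are singular. They are absolutely continuous with respect to convolutions with $\mu$, so they are diffuse and belong to $\mathcal C$. Lemma 4.4 applies to the law of $b$, and Lemma 4.3(1) applies to that of $w$.

Restrict all variables to $W_m$. Each of the pairs $(a,b+c)$ and $(a+b,c)$ determines $a+b+c$. Each of the pairs $(a,c)$ and $(a+b,b+c)$ determines $a-c$. In both cases the two pairs together determine $(a,b,c)$. By (2.1) and subadditivity,
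$$H(w)+H(a,b,c)\le H(a+b)+H(b+c)+H(a)+H(c).$$

The conditional joint law has relative entropy at most $\log(1/\mathbb P(Q))$ with respect to a product measure. The product of its own marginals minimizes relative entropy among product measures. Therefore
$$H(a,b,c)\ge H(a)+H(b)+H(c)-\log(1/\mathbb P(Q)).$$

Combine the two inequalities, divide by $m$ and pass to the limit:
$$\mathsf h_{\max}=\mathsf h(w)\le\mathsf h(a+b)+\mathsf h(b+c)-\mathsf h(b)\le\mathsf h^*+\eta/2.$$
This contradicts $\mathsf h^*\le\mathsf h_{\max}-\eta$. $\square$

### 4.4. Convolution powers with a persistent deficit

**Proposition 4.6.** *There is a diffuse virtually invariant measure $\nu$ such that $\mathsf h(\nu^{*j})\le\mathsf h_{\max}-\eta$ for every $j\ge1$.*

*Proof.* Write $x\sim y$ if $x-y$ is singular. This relation is symmetric and $\Sigma$-invariant.

It has positive $\mu\times\mu$-measure. Otherwise $x-y$ would be Haar distributed, so $|\widehat\mu|^2$ would vanish off $0$ and $\mu$ would be Haar.

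Apply Lemma 4.5 to $(a,b,c)=(-x,y,-z)$, where $x,y,z$ are independent with law $\mu$. It shows that $\sim$ is transitive on almost all triples. Put $B_y=\{x:x\sim y\}$. By Fubini's theorem, $B_x=B_y$ modulo null sets for almost every related pair $(x,y)$.

Hence there is a set $B=B_{y_0}$ of positive measure such that $B_x=B$ modulo null sets for almost every $x\in B$. The map $x\mapsto B_x$ into the measure algebra of $\mu$ is equivariant, and $B$ is an atom of its invariant distribution. So the class of $B$ has a finite orbit.

Thus $\nu=\mu(\cdot\mid B)$ is virtually invariant and diffuse, and $\nu\times\nu$-almost every pair is related.

Let $x_0,x_1,\dots$ be independent with law $\nu$, and put $s_j=x_1+\dots+x_j$. We claim that $x_0-s_j$ is almost surely singular for every $j\ge1$. We have just shown this for $j=1$. The inductive step is Lemma 4.5 with
$$(a,b,c)=(-s_j,\ x_0,\ -x_{j+1}).$$
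The law of $x_0-s_j$ therefore belongs to $\mathcal C$. By independence,
$$\mathsf h(s_j)\le\mathsf h(x_0-s_j)\le\mathsf h_{\max}-\eta.\qquad\square$$

### 4.5. Conclusion

Keep $\nu$, $x_i$ and $s_j$ from the last proof. The sequence $\mathsf h(s_j)$ is non-decreasing and bounded, so
$$\varepsilon_j=\mathsf h(s_{2j})-\mathsf h(s_j)\longrightarrow0.$$
Apply Corollary 2.7 to $s_j$ and $W_m$. We obtain subspaces $V_{j,m}\le W_m$ with
$$\lim_{\mathcal U}\frac{H_{V_{j,m}}(s_j)}m\le2c_p\varepsilon_j,\qquad \lim_{\mathcal U}\frac{\dim V_{j,m}}m\ge\eta-2c_p\varepsilon_j.$$
By independence, $H_V(x_1)\le H_V(s_j)$ for every $V$. Letting $j\to\infty$ gives
$$\inf_V\frac{H_V(x_1)}{\dim V}=0.$$

On the other hand, the law $\nu$ of $x_1$ is diffuse and invariant under a finite index subgroup $\Sigma_0$, and $M$ is admissible over $\Sigma_0$. This contradicts Proposition 4.2 for $\Sigma_0$. Hence $\mathcal C$ is empty, which proves Theorem 3.2 and with it Theorems 1.6, 1.7, 1.8 and 1.10. $\square$
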